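# Solvability of the Yamabe type problem at the second critical exponent for generic metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension $m\ge 6$. For a $C^2$-open and dense set of metrics $g$, and for every $h$ such that $-\Delta_g+h$ is coercive, we prove that the supercritical equation $-\Delta_gu+hu=u^{\frac{m+1}{m-3}}$ has infinitely many positive solutions. No condition on symmetry, topology or curvature is needed. The solutions concentrate along long closed geodesics contained in a horseshoe of the geodesic flow.

## 1. Introduction and statement of main results

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $m$, let $h\in C^\infty(M)$ and $q>2$. We study
$$-\Delta_gu+hu=u^{q-1},\qquad u>0\quad\text{in }M. \tag{1.1}$$
Testing with the first eigenfunction shows that (1.1) can be solved only if $-\Delta_g+h$ is coercive. The basic question is whether coercivity is enough.

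For $q<2^*_m=\frac{2m}{m-2}$ it is, by minimization. The case $q=2^*_m$ contains the Yamabe problem [A, S]; for general potentials see [BB, CM]. For $q>2^*_m$ the Sobolev embedding fails, and the results in the literature rely on symmetry, as in [PV, St], or on a small parameter in the equation.

The main results of the second kind concern the higher critical exponents
$$2^*_{m,k}=\frac{2(m-k)}{m-k-2}.$$
Solutions with $q$ close to $2^*_{m,k}$ were found by Micheletti, Pistoia and Vétois [MPV] for $k=0$ and by Dávila, Pistoia and Vaira [DPV] for $k=1$. The latter work builds on the Dirichlet problem treated by del Pino, Musso and Pacard [dPMP]. For general $k$, Deng, Musso and Pistoia obtained the following, where $\Omega$ is an explicit curvature function on $K$ and $a_N,b_N>0$.

**Theorem 1.1** ([DMP]). *Let $K$ be a closed non-degenerate minimal submanifold of dimension $k$, with $N=m-k\ge7$. Suppose that $-\Delta_Kd+a_N(h-\Omega)d\pm b_N/d=0$ has a non-degenerate positive solution. Then, along a sequence $\epsilon\to0$, problem (1.1) with $q=2^*_{m,k}\pm\epsilon$ has solutions concentrating on $K$.*

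These solutions blow up as $q\to 2^*_{m,k}$, so they give no information at the limiting exponent. The authors of [DMP] ask whether (1.1) has a solution when $q=2^*_{m,k}$, and they propose the case $h=\Omega$ as the higher analogue of the Yamabe equation. We answer the question for $k=1$, generic metrics and all potentials.

**Theorem 1.2.** *Let $m\ge6$. There is a set $\mathcal G$ of smooth metrics on $M$, open and dense in the $C^2$ topology, with the following properties. Let $g\in\mathcal G$, and let $h$ be any smooth function such that $-\Delta_g+h$ is coercive.*

*(i) For $q=2^*_{m,1}$, problem (1.1) has a sequence of smooth solutions $u_j$ with $\max u_j\to\infty$ and $\int_Mu_j^q\to\infty$.*

*(ii) For every $j$, problem (1.1) has at least $j$ solutions for all $q$ in some open interval containing $2^*_{m,1}$.*

*Moreover, every metric whose geodesic flow has a transverse homoclinic orbit, for instance every negatively curved metric, is a $C^\infty$ limit of metrics in $\mathcal G$.*

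Thus, for $g\in\mathcal G$, *the equation at the second critical exponent is solvable if and only if its linear part is coercive.* In the presence of symmetry the theorem reaches the other exponents.

**Corollary 1.3.** *Let $M=B\times_\varrho F$ be a warped product with $\dim F=k-1$ and $m-k\ge5$. Suppose that $\varrho^{2(k-1)}g_B$ belongs to the set $\mathcal G$ of $B$. If $h\in C^\infty(B)$ and $-\Delta_g+h$ is coercive, then (1.1) with $q=2^*_{m,k}$ has infinitely many solutions.*

Indeed, the substitution $u=\varrho^{(k-1)(m-k-2)/2}v$ turns (1.1), for functions on $B$, into an equation of the same form on $(B,\varrho^{2(k-1)}g_B)$ with coercive linear part.

The dimensions $m=4,5$, metrics outside $\mathcal G$, and $k\ge2$ without symmetry are not covered here.

We now describe the solutions. Put $N=m-1$. In Fermi coordinates $(t,x)$ along a closed geodesic $\gamma$,
$$u\approx\mu^{-\frac{N-2}2}\Big[w\Big(\frac x\mu\Big)+\varepsilon A\cos\Theta\;Z\Big(\frac x\mu\Big)\Big],\qquad \mu=\varepsilon\nu(t),$$
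where $w$ is the standard bubble of $\mathbb R^N$ and $Z$ is its unstable mode. In [dPMP, DPV, DMP] this mode produces resonances, which are avoided. We let it oscillate $n$ times along $\gamma$, with $\varepsilon\sim1/n$. The oscillation acts on $\nu$ as a repulsive singular force.

To balance this force without any assumption on $h$, we vary the geodesic. We choose $\gamma$ so that, at each of its points, another strand of $\gamma$ runs alongside at distance about $\delta$. In the range
$$\delta^{\frac{N-2}{N-4}}\ll\mu\ll\delta^{\frac N{N-2}}$$
the attraction between strands dominates the potential and the curvature, but is too weak to move the strands. The balance between attraction and oscillation can then be solved for every $h$.

Several ingredients come from earlier work. Periodic solutions created by the unstable mode of a ground state go back to Dancer [Da]. The use of a large integer as the parameter is due to Wei and Yan [WY]; see also [CWY]. The inner–outer decomposition and the linear theory follow [dPKW, dPMP], and the oscillation is treated by classical averaging. The density of horseshoes is a theorem of Contreras [Co], and Lemma 7.2 adapts an argument of Bonatti and Crovisier [BC].

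Section 2 solves the reduced problem. Section 3 introduces scaled variables, and Section 4 determines the parameters of the approximate solution. Theorem 1.2 is proved in Section 5. The proofs of a linear estimate and of the existence of the geodesics are postponed to Sections 6 and 7.

## 2. A nonlocal equation with a singular term

Set $N=m-1\ge5$, $p=\frac{N+2}{N-2}$, $\alpha=\frac{N-2}2$ and $P=-\Delta_g+h$. Let $w=\alpha_N(1+|\xi|^2)^{-\alpha}$ solve $-\Delta w=w^p$ in $\mathbb R^N$, and define
$$\Lambda_0=\alpha+\xi\cdot\nabla,\quad \Lambda_i=\partial_i,\quad Z_j=\Lambda_jw,\quad c_j=\int Z_j^2,\quad b=\int w^p .$$
The operator $\Delta+pw^{p-1}$ on $L^2(\mathbb R^N)$ has kernel spanned by $Z_0,\dots,Z_N$. Its positive spectrum consists of one simple eigenvalue $\omega^2$ [BE]. The normalized eigenfunction $Z$ is radial and decays exponentially. We also write $Z_{-1}=Z$ and $c_{-1}=1$.

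Fix $r_0>0$ small, depending on $g$. For a unit speed closed geodesic $\gamma:\mathbb R/\ell\mathbb Z\to M$, let $\mathcal R=R(\cdot,\dot\gamma)\dot\gamma$, and let $|t-t'|$ be the distance in $\mathbb R/\ell\mathbb Z$.

**Proposition 2.1.** *Let $0<\theta<1$. There is a $C^2$-open and dense set $\mathcal G$ of metrics, with the approximation property in Theorem 1.2, such that the following holds. Each $g\in\mathcal G$ has a sequence of simple closed geodesics $\gamma$, of lengths $\ell\to\infty$, and numbers $\delta\to0$, for which, with $\Gamma=\delta^{-\theta}$ and a fixed $C$:*

*(G1) $\ell\le\Gamma$, and $\delta\le\min_{|t'-t|\ge r_0}\operatorname{dist}(\gamma(t),\gamma(t'))\le\Gamma\delta$ for every $t$;*

*(G2) $\operatorname{dist}_{TM}(\dot\gamma(t),\dot\gamma(t'))\le C\operatorname{dist}(\gamma(t),\gamma(t'))$ for all $t,t'$;*

*(G3) $\|Y\|_\infty\le C\|\ddot Y+\mathcal RY\|_\infty$ for all normal fields $Y$ along $\gamma$.*

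The proof is in Section 7. From now on $\gamma$ is one of these geodesics, and $\delta$ is small depending on $g,h,\theta$.

**Convention.** We write $A\lesssim B$ if $A\le\Gamma^CB$ with $C$ depending only on $N$, and $A\approx B$ if $A\lesssim B\lesssim A$. The symbol $O(\cdot)$ has the same meaning. The number $\theta$ will be chosen in terms of $N$ alone.

The Green function $G$ of $P$ is comparable to $\operatorname{dist}^{1-N}$. In local coordinates, with a dimensional constant $C_m$,
$$G(X,X')=C_m|X-X'|_{g(X)}^{1-N}+G_1(X,X-X'),\qquad |\partial_X^i\partial_z^jG_1(X,z)|\le C|z|^{2-N-j}. \tag{2.1}$$
Let $\zeta\ge0$ be a smooth even function, zero for $|t|\le r_0$ and one for $|t|\ge2r_0$. Put $k(t,t')=\zeta(t-t')G(\gamma(t),\gamma(t'))$. When $\gamma(t)$ and $\gamma(t')$ lie in one chart, (G2) and the geodesic equation give
$$|\gamma^{(j)}(t)-\gamma^{(j)}(t')|\le C_j|\gamma(t)-\gamma(t')|.$$
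Together with (2.1) and (G1), this yields
$$|(\partial_t+\partial_{t'})^jk|\le C_jk,\qquad \int k(t,t')\,dt'\approx\delta^{2-N}. \tag{2.2}$$

Let $V=a_N(h-\Omega)$ along $\gamma$, where $a_N=\frac{4(N-1)}{N^2-4}$ and $\Omega=\frac{N-2}{4(N-1)}(S_g+\operatorname{Ric}(\dot\gamma,\dot\gamma))$. We only use that $V$ and its derivatives are bounded independently of $\gamma$. The reduced problem, for a positive function $\nu$ and a constant $I>0$, is
$$\ddot\nu=V\nu+\frac I{\nu^2}-\nu^{\alpha-1}\mathcal K\nu^\alpha,\qquad \int_0^\ell\frac{dt}\nu=1, \tag{2.3}$$
where $\mathcal KF(t)=\alpha b^2c_0^{-1}\varepsilon^{N-4}\int k(t,t')F(t')\,dt'$.

**Proposition 2.2.** *There is an integer $n$ such that $\varepsilon=\omega/(2\pi n)$ satisfies $\varepsilon^{N-4}\approx\delta^{N-2}$, and (2.3) has a solution $(\bar\nu,\bar I)$ with $\bar\nu\approx1$, $\bar I\approx1$ and $\|\bar\nu\|_{C^3}\lesssim1$. The linearization of (2.3) at this solution, from $C^2\times\mathbb R$ to $C^0\times\mathbb R$, has an inverse of norm $\lesssim1$.*

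*Proof.* Write $\mathcal K=\lambda\mathcal K_0$, where $\mathcal K_0$ has kernel $\delta^{N-2}k$. We shall take $\lambda\in[\Gamma^L,2\Gamma^L]$ with $L=L(N)$ large. Until the last step, the exponents hidden in $\lesssim$ do not depend on $L$.

*Step 1: the limit $\lambda=\infty$.* The map $z\mapsto-\frac1{\alpha+1}\log\mathcal K_0e^{\alpha z}$ contracts $C^0$ by the factor $\frac\alpha{\alpha+1}$. Its fixed point satisfies $\|z\|_\infty\le\|\log\mathcal K_01\|_\infty$. A multiple $\nu_0\approx1$ of $e^z$ therefore solves
$$\nu_0^{\alpha+1}\mathcal K_0\nu_0^\alpha=I_0,\qquad\int\nu_0^{-1}=1,$$
with a constant $I_0\approx 1$. The operator $\mathcal Pz=I_0^{-1}\nu_0^{\alpha+1}\mathcal K_0(\nu_0^\alpha z)$ is positivity preserving, fixes constants, and is symmetric in $L^2(dt/\nu_0)$. Hence it has norm one in $L^\infty$ and in $L^2(dt/\nu_0)$. Differentiating the equation, using (2.2), and inverting $\alpha+1+\alpha\mathcal P$ at each order gives $\|\nu_0\|_{C^4}\lesssim1$.

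*Step 2: the linearization.* At $(\nu_0,\lambda I_0)$ the linearization of (2.3) is
$$\mathcal M(z,j)=\Big(\ddot z-Vz+\lambda\mathcal Bz-j\nu_0^{-2},\ -\!\int z\nu_0^{-2}\Big),\qquad \mathcal Bz=I_0\nu_0^{-2}(\alpha+1+\alpha\mathcal P)\frac z{\nu_0}.$$
Here $\mathcal B$ is symmetric, $\int z\mathcal Bz\approx\int z^2$, and $\|\mathcal B^{-1}\|_{C^2\to C^2}\lesssim1$.

On the hyperplane $\int z\nu_0^{-2}=0$, consider the eigenvalues of $\int(\dot z^2+Vz^2)$ relative to $\int z\mathcal Bz$. The number of those below $3\Gamma^L$ is $\lesssim\Gamma^{L/2}$. So $[\Gamma^L,2\Gamma^L]$ contains an interval of length one whose distance from all of them is $\gtrsim\Gamma^{L/2}$. Changing $n$ by one changes $\lambda$ by $O(\varepsilon\lambda)=o(1)$, provided $\theta$ is small. We can thus choose $n$ with $\lambda$ in this interval.

If $\mathcal M(z,j)=(f,0)$, then $\|z\|_2\lesssim\lambda^{-1/2}\|f\|_2$, and the equation gives $|j|+\|\ddot z\|_2\lesssim\lambda^{1/2}\|f\|_2$. Interpolation yields $\|z\|_\infty\lesssim\lambda^{-1/4}\|f\|_2$. Also,
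$$\mathcal M\big(\nu_0,(2\alpha+1)\lambda I_0\big)=(f_0,-1),\qquad f_0=\ddot\nu_0-V\nu_0 .$$
In the norm $\|(z,j)\|=\|z\|_\infty+|j|/\lambda$ we conclude that
$$\|\mathcal M^{-1}(f,e)\|\lesssim\lambda^{-1/4}\|f\|_\infty+|e| .$$

*Step 3: the fixed point.* The error of $(\nu_0,\lambda I_0)$ in (2.3) is $(f_0,0)$. Comparison with $(\lambda^{-1}\mathcal B^{-1}f_0,0)$ shows that $\|\mathcal M^{-1}(f_0,0)\|\lesssim\lambda^{-1}$. On the ball of radius $\lambda^{-7/8}$, the nonlinear remainder composed with $\mathcal M^{-1}$ has Lipschitz constant $\lesssim\lambda^{3/4-7/8}$. For $L$ large, the contraction principle gives a solution and a Neumann series inverts its linearization. Now fix $L$, so that $\lambda\approx1$. The bounds on derivatives follow from the equation. ∎

## 3. The Laplace–Beltrami operator in scaled variables

Set
$$\kappa=\frac1{48N^2},\qquad \rho=\varepsilon^\kappa\delta,\qquad \rho_1=\varepsilon^{1-N\kappa},\qquad R=\frac{6\rho}{\varepsilon\min\bar\nu},\qquad \tau=N-\frac{11}4 .$$
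For $\theta$ small we have $\Gamma\le\varepsilon^{-\theta}$. We fix $\theta=\theta(N)$ so that each of the finitely many powers of $\Gamma$ below is at most $\varepsilon^{-\kappa/10}$. Then
$$\varepsilon^{-1/N}\le R\lesssim\varepsilon^{-2/3},\qquad \rho\lesssim\varepsilon^{1/3},\qquad \rho_1/\rho\le\varepsilon^{1/N}. \tag{3.1}$$
Throughout, $f(u)=u_+^{q-1}$ with $|q-2^*_{m,1}|\le\varepsilon^3$.

For functions on $\mathbb R_s\times\mathbb R^N_\xi$, let $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Let $\|F\|_r$ be the supremum over $(s,\xi)$ of $\langle\xi\rangle^r$ times the $L^{2m}$-average of $F$ on the ball with centre $(s,\xi)$ and radius $\langle\xi\rangle/2$. Put
$$\|\phi\|_{2,\tau}=\|\phi\|_\tau+\|\nabla\phi\|_{\tau+1}+\|\nabla^2\phi\|_{\tau+2},$$
where $\nabla$ acts in all variables. This norm controls $\langle\xi\rangle^\tau|\phi|$ and $\langle\xi\rangle^{\tau+1}|\nabla\phi|$ pointwise.

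For functions of $s$, put $|e|_*=\sup_{s_0}\|e\|_{L^{2m}(s_0,s_0+1)}$. Denote by $\langle\cdot,\cdot\rangle$ the $L^2$ product in $\xi$, and by $1_R$ the indicator of $\{|\xi|\le R\}$. By Hölder's inequality, the shell $|\xi|\sim2^i$ contributes at most $C2^{i(\frac1{2m}-\frac12)}\|F\|_{5/2}$ to $|\langle F,Z_j\rangle|_*$. Hence
$$|\langle F,Z_j\rangle|_*\le C\|F\|_{5/2}. \tag{3.2}$$

By (G1), Fermi coordinates $(t,x)$ built on a parallel frame are injective for $|x|\le\delta/3$, up to the identification $(t+\ell,x)\sim(t,Ox)$ given by the holonomy $O\in O(N)$. With $R_{ijij}$ the sectional curvatures,
$$\Delta_g=\partial_t^2+\Delta_x+\mathcal A+O(|x|^3)\partial_x^2+O(|x|^2)(\partial_t^2,\partial_t\partial_x,\partial_x)+O(|x|)\partial_t,$$
$$\mathcal A=\tfrac13\partial_i(R_{ikjl}x_kx_l\partial_j)+\nabla\Xi\cdot\nabla,\qquad \Xi=-\tfrac12\mathcal R_{ij}x_ix_j-\tfrac16R_{kikj}x_ix_j .$$

Let $\sigma=\varepsilon s$ and $'=d/d\sigma$. The parameters of our ansatz are
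$$y=(T,\nu,\varphi,\beta,A,\vartheta,\eta,\mathfrak c).$$
The first six are functions of $\sigma$, with $\varphi\in\mathbb R^N$ and $\beta=(\beta_0,\dots,\beta_N)$. The last two are constants. We require $T(\sigma+1)=T(\sigma)+\ell$. All other functions of $\sigma$ have period one, with the twist by $O$ understood for vectors and for functions of $\xi$.

With $\varkappa=1+\varepsilon\eta$, impose
$$T'=\varkappa\nu,\qquad\nu'=\varkappa\nu\beta_0,\qquad\varphi_i'=\varkappa\nu\beta_i, \tag{3.3}$$
and define
$$t=T(\sigma),\quad x=\varepsilon(\nu\xi+\varphi),\quad\mu=\varepsilon\nu,\qquad U(t,x)=\mu^{-\alpha}v(s,\xi),$$
$$v=w+aZ+\phi,\qquad a=\varepsilon A\cos\Theta,\qquad\Theta=\omega s+\vartheta .$$
Since $\omega/\varepsilon=2\pi n$, the function $U$ is well defined near $\gamma$. Write
$$\partial=\varkappa^{-1}\partial_s,\qquad B=\sum_{j=0}^N\beta_j\Lambda_j,\qquad\mathcal L=\partial_s^2+\Delta_\xi+pw^{p-1}.$$

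**Lemma 3.1.** *Assume (3.3) and $\partial a=-\varepsilon\omega A\sin\Theta$. Assume also that $\nu\approx1$, that $\varphi,\beta,A,\eta$ and $|y'|_*$ are $O(1)$, and that $\|\phi\|_{2,\tau}\le\varepsilon^{9/8}$. Then, for $|\xi|\le R$,*
$$\mu^{\alpha+2}(f(U)-PU)=\mathcal L\phi+(\partial^2a+\omega^2a)Z-\varepsilon\sum_{j=0}^N(\partial\beta_j)Z_j+\varepsilon^2E_2+E_3,$$
*where, with $\mathcal A$ acting in the variable $\nu\xi+\varphi$ and $h$ evaluated at $\gamma(T)$,*
$$E_2=(B+\beta_0)Bw+\omega A\sin\Theta\,(2B+\beta_0)Z+\tfrac{p(p-1)}2A^2\cos^2\Theta\;w^{p-2}Z^2+\nu^2(\mathcal A-h)w .$$
*We have $|E_2|\lesssim\langle\xi\rangle^{2-N}$ and $\|1_RE_3\|_{N-2}\lesssim\varepsilon^{17/8}$. The same bounds hold for Lipschitz constants with respect to $\|y\|_\infty+|y'|_*+\varepsilon^{-9/8}\|\phi\|_{2,\tau}$. Moreover, for $1\le i\le N$,*
$$\begin{aligned}\langle E_2,Z_0\rangle&=c_0V\nu^2+\omega^2A^2\cos^2\Theta+Q+(\cdots)\sin\Theta,\\ \langle E_2,Z_i\rangle&=-c_i\nu(\mathcal R\varphi)_i+(\cdots)\sin\Theta,\\ \langle E_2,Z\rangle&=-\omega\beta_0A\sin\Theta+(\cdots)+(\cdots)\cos^2\Theta .\end{aligned}\tag{3.4}$$
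*The dots do not depend on $\Theta$, and $Q$ is a quadratic form in $(\varphi,\beta_1,\dots,\beta_N)$.*

*Proof.* With $D=\partial-\varepsilon B$, the chain rule gives
$$\mu^{\alpha+1}U_t=Dv,\qquad\mu^{\alpha+2}U_{tt}=(D-\varepsilon\beta_0)Dv .$$
For $|\xi|\le R$ we have $|aZ|+|\phi|\le w/2$, so $f$ may be expanded to second order. The terms not displayed in the statement are bounded, up to a power of $\Gamma$, by
$$(1+|y'|)\big(\varepsilon^3\langle\xi\rangle^{3-N}+\varepsilon^2\langle\xi\rangle|\nabla\phi|+\varepsilon^2|\phi|\big)+\varepsilon\langle\xi\rangle|\nabla^2\phi|+\varepsilon|\nabla\phi|+w^{p-2}(|aZ|+|\phi|)|\phi| .$$
The first term includes the error $O(\varepsilon^3w^p)$ coming from $q\ne2^*_{m,1}$. By (3.1), the whole expression has norm $\lesssim\varepsilon^3R+\varepsilon^{17/8}\lesssim\varepsilon^{17/8}$. Each term is a smooth function of $y$, $y'$ and the derivatives of $\phi$. Differentiating it gives the Lipschitz bounds.

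For (3.4) we use parity and the following identities. First, $\langle(\Lambda_0+1)F,F\rangle=0$ for $F=Z,Z_j$, and $(\Lambda_0+1)Z_i=\partial_iZ_0$. Second, the positive eigenvalue at $l^\alpha w(l\xi)$ is $l^2\omega^2$, and differentiation at $l=1$ gives
$$p(p-1)\int w^{p-2}Z^2Z_0=2\omega^2 .$$
Third, at $\varphi=0$ we have $\mathcal Aw=\nabla\Xi\cdot\nabla w$. The term $c_0V\nu^2$ then comes from
$$\langle w,Z_0\rangle=-\int w^2=-a_Nc_0,\qquad \langle\xi\cdot\nabla w,Z_0\rangle=\frac{3N(N-2)}{4(N-1)}\int w^2 .$$
Finally, integration by parts shows that $\nu^2\langle\mathcal Aw,Z_i\rangle$ is $c_i\nu$ times the $i$-th derivative at $\varphi$ of $\frac16R_{kjkl}x_jx_l+\Xi=-\frac12\mathcal R_{jl}x_jx_l$. ∎

## 4. Construction of an approximate solution

The correction $\phi$ will be found by means of the following statement, proved in Section 6.

**Proposition 4.1.** *Let $F$ be periodic in $s$ and compactly supported in $\xi$, with $\|F\|_{\tau+2}<\infty$ and $\langle F,Z_j\rangle=0$ for $j=-1,\dots,N$ and almost every $s$. Then $\mathcal L\phi=F$ has a unique periodic solution with $\|\phi\|_{2,\tau}<\infty$ satisfying the same orthogonality conditions. Moreover $\|\phi\|_{2,\tau}\le C\|F\|_{\tau+2}$, with $C$ depending only on $N$.*

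We next choose $y$. The field that the other strands create at $\gamma(T)$ will turn out to be $\varepsilon^2\Psi$ in scaled variables, where
$$\Psi=b\,\varepsilon^{N-4}\nu^\alpha\int k(T,t')\,\nu^\alpha(T^{-1}t')\,dt' .$$
Put $E_*=E_2+pw^{p-1}\Psi$. Given periodic functions $e=(e_{-1},\dots,e_N)$, set
$$H_j=c_j^{-1}\langle E_*,Z_j\rangle+e_j,\qquad H=\omega^{-1}H_{-1}+\mathfrak cA^{-1}\sin\Theta .$$
For $t_0\in\mathbb R$, we complete (3.3) with
$$\begin{gathered}\beta_j'=\varkappa H_j\quad(0\le j\le N),\qquad A'=\varkappa H\sin\Theta,\qquad\vartheta'=\omega\eta+\varkappa A^{-1}H\cos\Theta,\\ \int_0^1T\,d\sigma=t_0,\qquad\vartheta(0)=0 .\end{gathered} \tag{4.1}$$
Direct differentiation shows that these equations imply
$$\partial a=-\varepsilon\omega A\sin\Theta,\qquad\partial^2a+\omega^2a=-\varepsilon^2\omega H,\qquad\partial\beta_j=\varepsilon H_j . \tag{4.2}$$

Define $\bar y=\bar y(t_0)$ as follows. Let $\bar T'=\bar\nu(\bar T)$ with $\int_0^1\bar T=t_0$. The constraint in (2.3) gives $\bar T(\sigma+1)=\bar T(\sigma)+\ell$. Take $\nu=\bar\nu\circ\bar T$, $\beta_0=\dot{\bar\nu}\circ\bar T$ and $A=(2c_0\bar I/\omega^2\nu)^{1/2}$, and set the other components equal to zero.

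Split the functions in $y$ into $y_1=(T,\nu,\varphi)$ and $y_2=(\beta,A,\vartheta)$, and use the norm
$$\|y\|=\|y_1\|_{C^1}+\|y_2\|_\infty+\varepsilon^{1/2}|y_2'|_*+|\eta|+|\mathfrak c| .$$

**Lemma 4.2.** *If $|e|_*\le\varepsilon^{\kappa/2}$, then (3.3) and (4.1) have a unique solution with $\|y-\bar y\|\le\varepsilon^{\kappa/4}$. It satisfies $|y'|_*\lesssim1$. The map $(t_0,e)\mapsto y$ has Lipschitz constant $\lesssim1$, from $|t_0|+|e|_*$ to $\|y\|_\infty+|y'|_*$.*

*Proof.* Write the system as $\mathcal F(y)=0$. Measure the errors $(f_1,f_2)$ in the equations for $(y_1,y_2)$ by
$$\|f_1\|_\infty+\sup_{0\le\sigma\le1}\Big|\int_0^\sigma f_2\Big|+\varepsilon^{1/2}|f_2|_* ,$$
and the errors in the two scalar conditions by their absolute values.

*Step 1: the averaged system.* Put $\varkappa=1$ and $e=0$, and average the right sides over $\Theta$. We use (3.4) and $\langle pw^{p-1},Z_0\rangle=-\alpha b$. In terms of $I=\omega^2\nu A^2/2c_0$, the result is (3.3) together with
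$$\beta_0'=V\nu^2+\frac I\nu-\nu^\alpha\mathcal K\nu^\alpha+\frac Q{c_0},\qquad\beta_i'=-\nu(\mathcal R\varphi)_i,\qquad I'=\frac{\omega^2}{2c_0}\mathfrak c\,\nu,\qquad\vartheta'=\omega\eta .$$
Here $\mathcal K$ acts in the variable $t=T(\sigma)$. By (2.3), $\bar y$ solves this system.

Let $\mathcal M_0$ be the linearization at $\bar y$. We claim that $\|\mathcal M_0^{-1}\|\lesssim1$. Subtracting the periodic solution of $z'+z=f$, whose norm is controlled by that of $f$, reduces the claim to bounded continuous data. The linear system decouples into three blocks. The block $(\vartheta,\eta)$ is solved by integration. The block $(\varphi,\beta_1,\dots,\beta_N)$ is the Jacobi equation, and is inverted by (G3).

In the last block, write the variation of $T$ as $\bar\nu\varsigma$, and subtract $\varsigma\bar y'$ from the variation of $y$. What remains is the variation at fixed $t$, which we denote by hats. The equation for $T$ becomes $\bar\nu\varsigma'=\hat\nu+{}$data. Substituting it into the other equations gives their linearizations in the variable $t$. Periodicity of $\hat I$ determines $\hat{\mathfrak c}$, and determines $\hat I$ up to a constant. Periodicity of $\varsigma$ prescribes $\int\hat\nu\bar\nu^{-2}dt$. So $\hat\nu$ and the constant solve the linearization of (2.3), which is inverted by Proposition 2.2. The condition on $\int T$ fixes the mean of $\varsigma$. This proves the claim.

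*Step 2: the full system.* We have
$$\|D\mathcal F(y)-D\mathcal F(\bar y)\|\lesssim\|y-\bar y\| .$$
This is clear for the local terms. For $\Psi$, put $F=\nu^\alpha\circ T^{-1}$. By (2.2), $\mathcal K$ has norm $\lesssim1$ on $C^0$, $C^1$ and $C^2$. Since $\bar y$ is bounded in $C^2$, we have $\|F-\bar F\|_{C^1}\lesssim\|y-\bar y\|$. A variation $(z_T,z_\nu)$ of $(T,\nu)$ changes $F$ by
$$(\alpha\nu^{\alpha-1}z_\nu)\circ T^{-1}-\dot F\,z_T\circ T^{-1}.$$
This differs uniformly from its value at $\bar y$ by $O(\|y-\bar y\|\|z\|)$, and the value at $\bar y$ has Lipschitz constant $O(\|z\|)$. The estimate follows.

Up to terms of size $O(|e|_*+\varepsilon)$, the expression $\mathcal F(\bar y)$ occurs only in the equations for $y_2$, and is a finite sum of terms $F_l(\sigma)e^{il\omega\sigma/\varepsilon}$ with $l\neq0$. The same is true of $(D\mathcal F(\bar y)-\mathcal M_0)z$ for $\|z\|\le1$. In both cases $\|F_l\|_\infty\lesssim1$ and $\|F_l'\|_{L^1}\lesssim\varepsilon^{-1/2}$. One integration by parts gives
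$$\|\mathcal F(\bar y)\|+\|D\mathcal F(\bar y)-\mathcal M_0\|\lesssim\varepsilon^{1/2}+|e|_* .$$
The contraction principle now gives existence, uniqueness, and Lipschitz dependence in $\|\cdot\|$. The equations themselves then give the statements about $|y'|_*$. ∎

## 5. The global solution

The data are now $(t_0,e,\phi)$, with $|e|_*\le\varepsilon^{\kappa/2}$ and $\|\phi\|_{2,\tau}\le\varepsilon^{9/8}$. They determine $y$ by Lemma 4.2, and hence $U$. We give them the norm
$$|t_0|+|e|_*+\varepsilon^{-9/8}\|\phi\|_{2,\tau}.$$
We say that a quantity is $O^*(B)$ if both its size and its Lipschitz constant with respect to the data are $\lesssim B$. Functions on $M$ are compared at a fixed point of $M$, and functions of $(s,\xi)$ at fixed $(s,\xi)$.

Let $\chi=\chi_0(|x|/\rho)$ and $\chi_1=\chi_0(|x|/\rho_1)$, where $\chi_0$ is a cutoff equal to one on $[0,1]$ and to zero on $[2,\infty)$. The support of $\chi$ lies in $\{|\xi|\le R\}$. We seek $u=\chi U+\psi$, where
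$$P\psi=[\Delta_g,\chi]U+\mathcal N,\qquad\mathcal N=(1-\chi_1)\big(f(\chi U+\psi)-\chi f(U)\big). \tag{5.1}$$
If (5.1) holds, then
$$f(u)-Pu=\chi\big[f(U)-PU+\chi_1(f(U+\psi)-f(U))\big]. \tag{5.2}$$
Let $d=\operatorname{dist}(\cdot,\gamma)$ and $W=\varepsilon^\alpha(\rho+d)^{2-N}$.

**Lemma 5.1.** *Problem (5.1) has a solution $\psi=O^*(W)$. On the support of $\chi_1$, as a function of $(s,\xi)$,*
$$\mu^\alpha\psi=\varepsilon^2\Psi+O^*(\varepsilon^{2+\kappa}). \tag{5.3}$$

*Proof.* *Step 1: potential estimates.* Write $G[F]=P^{-1}F$. Put
$$S^\sharp=\varepsilon^\alpha\rho^{-N}1_{\{d\le2\rho\}},\qquad\mathcal V=\varepsilon^2(\rho_1+d)^{-4}.$$
Cut $\gamma$ into $O(1)$ short arcs. Each of $S^\sharp$ and $\mathcal VW$ is at most the sum of the corresponding functions for the arcs. Integration along an arc leaves a convolution with $|x|^{2-N}$ or $|x|^{1-N}$ in $\mathbb R^N$. As $(\varepsilon/\rho_1)^2=\varepsilon^{2N\kappa}$, we obtain
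$$G[S^\sharp]+\rho\,|\nabla G|[S^\sharp]\lesssim W,\qquad G[\mathcal VW]+\rho_1|\nabla G|[\mathcal VW]\lesssim\varepsilon^{2N\kappa}W. \tag{5.4}$$

By (G1) and (G2), the field $\partial_t$ on $\{d\le3\rho\}$ has bounded Lipschitz constant in $M$. Extend it to a field $\mathcal T$ on $M$ with bounded Lipschitz norm. Integration by parts gives
$$\mathcal TG[F]=G[\mathcal TF]+G'[F],\qquad G'=(\mathcal T_X+\mathcal T_{X'})G+G\operatorname{div}\mathcal T . \tag{5.5}$$
By (2.1), $|G'|\le CG$.

*Step 2: the source.* Put $F=\nu^\alpha\circ T^{-1}$ and $S_*=[\Delta_x,\chi](\alpha_N|x|^{2-N})$. The Newtonian potential of $S_*$ in $\mathbb R^N$ is $(1-\chi)\alpha_N|x|^{2-N}$. In particular it vanishes for $|x|\le\rho$, and $\int S_*=b$. Decompose
$$[\Delta_g,\chi]U=\varepsilon^\alpha FS_*+S_1+S_2,\qquad S_2=[\Delta_g,\chi]U_2,\quad U_2=\mu^{-\alpha}(aZ+\phi).$$
By the Gauss lemma, the commutator differentiates only in $|x|$. The explicit form of $w$ then shows that $S_1$ is $O^*((\varepsilon/\rho+\rho^2)S^\sharp)$, and that $\partial_tS_1$ has the same size.

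On $\rho\le|x|\le2\rho$ we have $|U_2|+\rho|\nabla U_2|\lesssim\varepsilon^{1/8}\rho W$. A unit change of the data moves $s$, at fixed $t$, by $O(1/\varepsilon)$. Hence $U_2=O^*(\varepsilon^{1/8}W)$ there. To estimate the Lipschitz constant of $G[S_2]$, write
$$S_2=2\operatorname{div}(U_2\nabla\chi)-U_2\Delta_g\chi$$
and integrate by parts. By (5.4) and (5.5), the function $\psi_1=G[S_1+S_2]$ satisfies
$$\psi_1=O^*(\varepsilon^{2N\kappa}W),\qquad|\mathcal T\psi_1|+\rho_1|\nabla\psi_1|\lesssim\varepsilon^{2N\kappa}W. \tag{5.6}$$
Similarly, $G[\varepsilon^\alpha FS_*]=O^*(W)$ and its $\mathcal T$-derivative is $O(W)$.

*Step 3: the nonlinear term.* On $\rho_1\le|x|\le2\rho$ we have $U\approx\varepsilon^\alpha|x|^{2-N}$, $|U_t|\lesssim U$ and $U=O^*(U)$. For $|\psi|\lesssim W$ it follows that
$$|\mathcal N|+|U\partial_U\mathcal N|\lesssim\mathcal VW,\qquad|\partial_\psi\mathcal N|\lesssim\mathcal V .$$
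By (5.4), problem (5.1) is solved by contraction in a ball $|\psi|\le\Gamma^CW$, and $\psi=O^*(W)$. Since $\mathcal T\chi=\mathcal T\chi_1=0$, we have $|\mathcal T\mathcal N|\lesssim\mathcal V(W+|\mathcal T\psi|)$. Using (5.5) and absorbing, we get $|\mathcal T\psi|\lesssim W$. Therefore (5.6) also holds for $\psi_1=\psi-G[\varepsilon^\alpha FS_*]$.

*Step 4: the main term.* For a general function $F$ on $\gamma$, let
$$\mathcal EF(t,x)=G[FS_*](t,x)-b\int k(t,t')F(t')\,dt' .$$
We claim that, for $|x|\lesssim\rho_1$,
$$|\mathcal EF|+\rho_1|\nabla_x\mathcal EF|+|\partial_t\mathcal EF-\mathcal E\dot F|\lesssim\varepsilon^\kappa\delta^{2-N}\|F\|_{C^{1/2}}. \tag{5.7}$$
The gradient term is bounded by $\rho_1\rho^{1-N}\|F\|_\infty$, which suffices by (3.1). For the other two, split the integral over $(t',x')$ by means of $\zeta(t-t')$.

In the far part, replace $x$ and $x'$ by zero. By (2.1) and (G2), this changes the kernel and its $(\partial_t+\partial_{t'})$-derivative by $O(\rho\operatorname{dist}^{-N})$. The total error is $O(\rho\delta^{1-N})$.

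In the near part, the kernel is the Euclidean one plus a remainder. The remainder and its $(\partial_t+\partial_{t'})$-derivative are $O(\operatorname{dist}^{2-N})$, and so contribute $O(\rho^{3-N})$. The Euclidean part commutes with $\partial_t$. In it, replacing $F(t')$ by $F(t)$ and removing the cutoff costs $O(\rho^{5/2-N})\|F\|_{C^{1/2}}$. What is left is a multiple of the Newtonian potential of $S_*$ at $x$, which is zero. This proves (5.7).

For $F=\nu^\alpha\circ T^{-1}$, Lemma 4.2 bounds $\ddot F$ in $L^2$. Hence $\|\dot F\|_{C^{1/2}}\lesssim1$, and $F=O^*(1)$ in $H^1\subset C^{1/2}$. At fixed $(s,\xi)$ in the support of $\chi_1$, a unit change of the data moves $t$ by $O(1)$ and $x$ by $O(\rho_1)$. Now (5.3) follows from (5.6), (5.7) and
$$\varepsilon^{2\alpha}\delta^{2-N}\approx\varepsilon^2,\qquad \varepsilon^{\alpha+2N\kappa}W\lesssim\varepsilon^{2+\kappa}.\qquad ∎$$

**Proof of Theorem 1.2.** *Step 1: reduction to one equation.* For $|\xi|\le R$ put
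$$E=\varepsilon^2E_2+E_3+\mu^{\alpha+2}\chi_1\big(f(U+\psi)-f(U)\big).$$
The last term is supported in $|\xi|\lesssim\varepsilon^{-N\kappa}$. By (5.3) it equals
$$\chi_1pw^{p-1}\big(\varepsilon^2\Psi+O^*(\varepsilon^{2+\kappa})\big).$$
With Lemma 3.1 and (3.1), this gives
$$1_RE=O^*(\varepsilon^{2-1/48})\ \text{ in }\|\cdot\|_{N-2},\qquad1_RE-\varepsilon^2E_*=O^*(\varepsilon^{2+\kappa})\ \text{ in }\|\cdot\|_{5/2}. \tag{5.8}$$

For each $s$, let $\sum_{j=-1}^N(\pi_jE)Z_j$ be the orthogonal projection of $E$ onto the span of the $Z_j$ in $L^2(|\xi|\le R)$. The Gram matrix differs from $\operatorname{diag}(c_j)$ by $O(1/R)$. Using Proposition 4.1, define a map $(e,\phi)\mapsto(\tilde e,\tilde\phi)$ by
$$\tilde e_j=\varepsilon^{-2}\pi_jE-c_j^{-1}\langle E_*,Z_j\rangle,\qquad\mathcal L\tilde\phi=-1_R\Big(E-\sum_j(\pi_jE)Z_j\Big).$$
By (3.2) and (5.8), $\tilde e=O^*(\varepsilon^\kappa)$ in $|\cdot|_*$. On functions supported in $|\xi|\le R$ we have $\|\cdot\|_{\tau+2}\le CR^{5/4}\|\cdot\|_{N-2}$. Hence, in $\|\cdot\|_{2,\tau}$,
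$$\tilde\phi=O^*(\varepsilon^{2-\frac1{48}-\frac56})=O^*(\varepsilon^{\frac98+\frac1{48}}).$$
So the map is a contraction of the set of admissible $(e,\phi)$. Its fixed point has Lipschitz constant $\lesssim1$ in $t_0$.

Let $u_{t_0}=\chi U+\psi$ be the corresponding function. At the fixed point $\varepsilon^2H_j=\pi_jE$. Therefore (4.2), Lemma 3.1 and (5.2) give
$$Pu_{t_0}-f(u_{t_0})=\mathfrak c(t_0)\,\varepsilon^2\omega\,\chi\,\mu^{-\alpha-2}A^{-1}\sin\Theta\;Z . \tag{5.9}$$
Replacing $t_0$ by $t_0+\ell$ amounts to the shift $\sigma\mapsto\sigma+1$. By uniqueness, $u_{t_0+\ell}=u_{t_0}$.

*Step 2: the last equation.* Let
$$J(t_0)=\int_M\Big(\tfrac12u_{t_0}Pu_{t_0}-\tfrac1q(u_{t_0})_+^q\Big).$$
The function $u_{t_0}$ is Lipschitz in $t_0$ in the uniform norm, and the right side of (5.9) is continuous in $t_0$. Hence $J$ is Lipschitz, and for almost every $t_0$ its derivative is the integral of (5.9) against $\partial_{t_0}u_{t_0}$.

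Denote by a subscript $t_0$ the derivative at fixed $(s,\xi)$. At fixed $(t,x)$ we have
$$\mu^\alpha\partial_{t_0}U=v_{t_0}-\frac{\nu_{t_0}}\nu\Lambda_0v-\frac{\varphi_{t_0}}\nu\cdot\nabla_\xi v-\frac{T_{t_0}}\mu Dv .$$
Since $\langle Z_j,Z\rangle=0$ for $j\ge0$, the products of the first three terms with $Z$ are $O(\varepsilon)$. The same holds for $\mu^\alpha\partial_{t_0}\psi$. By (4.2), the last term contributes
$$\omega\nu^{-1}AT_{t_0}\sin\Theta+O(\varepsilon^{1/8}).$$
The volume element is $\varkappa\nu\mu^N(1+O(|x|^2))\,d\sigma\,d\xi$, and $N=2\alpha+2$. Thus
$$J'(t_0)=\mathfrak c(t_0)\,\varepsilon^2\omega^2\Big(\int_0^1T_{t_0}\sin^2\Theta\,d\sigma+o(1)\Big).$$
By (4.1), $\int_0^1T_{t_0}=1$. Since $|T_{t_0}'|+|\vartheta'|_*\lesssim1$, an integration by parts gives $\int_0^1 T_{t_0}\cos2\Theta=O(\varepsilon)$. Therefore
$$J'(t_0)=\mathfrak c(t_0)\,\varepsilon^2\omega^2\big(\tfrac12+o(1)\big),$$
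uniformly in $t_0$. As $J$ is periodic and $\mathfrak c$ is continuous, $\mathfrak c$ vanishes at some $t_0$.

*Step 3: conclusion.* For this $t_0$ we have $u=G[u_+^{q-1}]$ with $u_+\not\equiv0$. So $u$ is a positive smooth solution of (1.1). By construction $\max u\approx\varepsilon^{-\alpha}$, and the region $|\xi|\le1$ alone gives $\int u^q\ge\ell/C$.

Letting $\gamma$ run through the sequence of Proposition 2.1 proves (i). For (ii), use $j$ of these geodesics with $\varepsilon_1\gg\dots\gg\varepsilon_j$, and take $|q-2^*_{m,1}|\le\varepsilon_j^3$. The solutions are distinguished by their maxima. Since $\theta$ depends only on $N$, the set $\mathcal G$ does not depend on $h$. ∎

## 6. A linear problem: proof of Proposition 4.1

The argument follows the linear theory of [dPMP]. For $0<r<N-2$, the Laplacian of $\mathbb R^{1+N}$ is an isomorphism from $\|\cdot\|_{2,r}$ to $\|\cdot\|_{r+2}$. Indeed, the Newtonian potential of $\langle\xi\rangle^{-r-2}$ is at most $C\langle\xi\rangle^{-r}$, and interior $W^{2,2m}$ estimates apply on each ball. Note that $2<\tau<N-2$. In particular, the products $\langle\phi,Z_j\rangle$ converge.

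*Step 1: a Liouville property.* Suppose that $\mathcal L\phi=0$, $\|\phi\|_{2,\tau}<\infty$, and $\langle\phi,Z_j\rangle=0$ for all $j$ and $s$. Since $w^{p-1}\le C\langle\xi\rangle^{-4}$, we get $\|\phi\|_{2,r}<\infty$ for every $r<N-2$. As $N-2>N/2$, the function $\int\phi^2d\xi$ is bounded, and
$$\frac12\frac{d^2}{ds^2}\int\phi^2d\xi=\int\phi_s^2\,d\xi+\int\big(|\nabla_\xi\phi|^2-pw^{p-1}\phi^2\big)d\xi\ge\int\phi_s^2\,d\xi .$$
A bounded convex function is constant. So $\phi_s=0$, and $\phi$ lies in the span of $Z_0,\dots,Z_N$. Hence $\phi=0$.

*Step 2: the estimate.* For a fixed large $R_0$, the isomorphism above gives
$$\|\phi\|_{2,\tau}\le C\|\mathcal L\phi\|_{\tau+2}+C\sup_{|\xi|\le R_0}|\phi| .$$
If the estimate of the proposition failed, there would be functions $\phi_i$ satisfying the orthogonality conditions, with $\|\phi_i\|_{2,\tau}=1$ and $\|\mathcal L\phi_i\|_{\tau+2}\to0$. After translations in $s$, a subsequence converges locally to a nonzero solution of $\mathcal L\phi=0$. Orthogonality passes to the limit because $\tau>2$. This contradicts Step 1.

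*Step 3: existence.* On periodic functions, $\mathcal L$ is a compact perturbation of the Laplacian, so it is Fredholm of index zero. By Step 1, every element of its kernel has the form $\sum_j\gamma_j(s)Z_j$. By symmetry the range is orthogonal to the kernel, and by the index it is the whole orthogonal complement. Thus $\mathcal L\phi=F$ is solvable. The function $\sum_jc_j^{-1}\langle\phi,Z_j\rangle Z_j$ belongs to the kernel, and subtracting it gives the required solution. ∎

## 7. Long closed geodesics: proof of Proposition 2.1

We use the following theorem of Contreras [Co]: *on a closed manifold of dimension at least two, the smooth metrics whose geodesic flow has a nontrivial hyperbolic basic set form a $C^2$-open and dense set.* We also use standard facts on hyperbolic sets, namely persistence, cone fields and the Smale–Birkhoff theorem [KH].

A nontrivial basic set contains a *loop*. By this we mean a hyperbolic closed geodesic $\gamma_0$, of prime length $\ell_0$, together with a transverse homoclinic geodesic $\gamma_1$. Let $\mathcal H_0\subset SM$ be the union of the two orbits. Let $\Phi^t$ be the flow, $\pi:SM\to M$ the projection, and $\lambda$ the least positive Lyapunov exponent of $\gamma_0$.

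Along each of the two geodesics, consider the symplectic space of normal Jacobi fields. Let $E^{uu}$ and $E^{ss}$ be the isotropic subspaces of fields that decay at an exponential rate larger than $\lambda$, as $t\to-\infty$ and as $t\to+\infty$ respectively. Let $E^c$ be the symplectic complement of their sum. We call the loop *regular* if:

- **(R1)** the symplectic form pairs $E^{uu}$ and $E^{ss}$ non-degenerately;
- **(R2)** no nonzero Jacobi field in $E^c$ has a zero;
- **(R3)** in neither time direction does $\dot\gamma_1$ approach the orbit of $\gamma_0$ at an exponential rate larger than $\lambda$;
- **(R4)** $\pi$ is injective on $\mathcal H_0$.

**Lemma 7.1.** *A metric with a loop is a $C^\infty$ limit of metrics with a regular loop.*

*Proof.* Call an arc of $\gamma_1$ *free* if it has a neighbourhood meeting no other part of $\gamma_0\cup\gamma_1$. Call an arc of $\gamma_0$ free if it has a neighbourhood meeting no other part of $\gamma_0$. Geodesic segments that do not overlap cross finitely often, and the tails of $\gamma_1$ converge to $\gamma_0$. So every arc contains a free one. We use two standard perturbations; compare [Ra, RR, Co].

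(a) Take a curve close to $\gamma_0$ or $\gamma_1$ that is geodesic outside finitely many free arcs. It is a geodesic of a nearby metric $e^{2\phi}g$, with $\phi$ supported near those arcs. It suffices to take $\phi=0$ on the curve and $\nabla\phi$ equal to its curvature vector. In particular, a crossing can be removed: replace a short arc through it by a nearby geodesic arc missing the other branches, and interpolate on free arcs.

(b) On a free arc, add $-B_{ij}(t)x_ix_j\,dt^2$, cut off in $x$, to the metric. This preserves the geodesic and changes $\mathcal R$ to $\mathcal R+B$. We may thus assume that $\mathcal R$ has simple spectrum at a point of the arc. Then the map from $B$ to the transfer matrix of the Jacobi equation is a submersion into $Sp(2N)$ near $B=0$.

To see this, note that the variations of the transfer matrix correspond to the quadratic forms $\int Y\cdot BY\,dt$ on Jacobi fields. If these did not span, a nonzero symmetric tensor $\sum\pm Y_i\otimes Y_i$ would satisfy $\sum\pm Y_i(t)Y_i(t)^{\top}\equiv0$ on the arc. Put $Q=\sum\pm Y_i\dot Y_i^\top$ and $S=\sum\pm\dot Y_i\dot Y_i^\top$. Differentiation gives $Q+Q^\top=0$ and $\dot Q=S$, so $S=0$. Then $0=\dot S=[Q,\mathcal R]$, so $Q=0$ at the point of simple spectrum. The tensor therefore vanishes, a contradiction.

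The loop persists under all these perturbations. By (a), make $\gamma_0$ simple. By (b), arrange that its multipliers are simple, with distinct moduli except for conjugate pairs. Then $\dim E^c\le4$.

Subspaces of dimension $\dim E^c$ that meet the vertical $N$-plane form a finite union of submanifolds of the Grassmannian, of codimension at least $N-\dim E^c+1\ge2$. Apply (b) on two disjoint free arcs of $\gamma_0$. For each $t$, the variations of the monodromy based at $t$ then include all infinitesimal conjugations. Since $Sp(2N)$ acts transitively on symplectic subspaces of a given dimension, $B\mapsto E^c(t)$ is a submersion. By parametric transversality, the curve $t\mapsto E^c(t)$ misses the bad set for almost every small $B$ in a finite-dimensional family. This gives (R2) along $\gamma_0$, where (R1) is automatic.

These properties hold in a $C^\infty$-open set of metrics. Within it, each of the following conditions is open and dense.

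- Condition (R1) along $\gamma_1$. Here $E^{uu}$ is determined by the past and $E^{ss}$ by the future. So (b) moves one relative to the other by an arbitrary small symplectic map.
- Condition (R3). By (a), replace the two halves of $\gamma_1$ by nearby orbits of the unstable and stable manifolds of $\gamma_0$ that lie outside the strong ones.
- Condition (R2) along $\gamma_1|_{[-j,j]}$, given (R1). Apply (b) on one free arc before time $-j$ and one after time $j$. This moves $E^{uu}$ and $E^{ss}$ independently. So $B\mapsto E^c(t)$ is again a submersion, and the codimension count applies.
- The arc $\gamma_1|_{[-j,j]}$ is embedded and disjoint from $\gamma_0$. This follows from (a).

Baire's theorem completes the proof. ∎

Now fix a metric $g_0$ with a regular loop, and add the flow direction to $E^c$. By (R1), $E^{ss}\oplus E^c\oplus E^{uu}$ is a continuous invariant splitting over $\mathcal H_0$. Orbits in $\mathcal H_0$ spend bounded time outside any neighbourhood of the periodic orbit. Hence $E^{uu}$ expands and $E^{ss}$ contracts at a rate larger than $\lambda$, while $D\Phi^{t}|_{E^c}$ grows at rate at most $\lambda$ in both time directions. We identify the unit tangent bundles of nearby metrics by scaling.

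**Lemma 7.2.** *Let $\eta>0$. There are a neighbourhood $\mathcal U$ of $\mathcal H_0$ and a $C^2$-neighbourhood of $g_0$ with the following property. For $g$ in the latter, the maximal invariant set $\mathcal H$ in $\overline{\mathcal U}$ is hyperbolic with rate at least $(1-\eta)\lambda$, the map $\pi|_{\mathcal H}$ is bi-Lipschitz onto its image, and*
$$\operatorname{dist}(\Phi^tz,\Phi^tz')\le Ce^{(1+\eta)\lambda|t|}\operatorname{dist}(z,z')\qquad(z,z'\in\mathcal H,\ t\in\mathbb R). \tag{7.1}$$

*Proof.* Hyperbolicity with this rate follows from cone fields. Let $g_i\to g_0$ in $C^2$. Let $z_i\ne z_i'$ converge to a common point, and suppose that their $g_i$-orbits stay within $1/i$ of $\mathcal H_0$. We claim that every limiting direction of the chords $z_i'-z_i$ lies in $E^c$.

Suppose that such a direction has a nonzero $E^{uu}$ component; the case of $E^{ss}$ is symmetric. Choose $\lambda'>\lambda$, a time $t_1$, and a cone field around $E^{uu}$ that $D\Phi^{t_1}$ maps strictly into itself and expands by more than $e^{\lambda't_1}$. For large $i$, the same holds for chords shorter than a fixed $r>0$.

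After a bounded number of steps the chord enters the cone. It then grows until its length is comparable to $r$, and this takes a number of steps tending to infinity. In the limit we obtain distinct points $z,z'\in\mathcal H_0$ with
$$\operatorname{dist}(\Phi^{-t}z,\Phi^{-t}z')\le Ce^{-\lambda't}\qquad(t\ge0).$$
They cannot both lie on the periodic orbit. If exactly one does, (R3) is violated. Otherwise we may assume $z'=\Phi^{-t_2}z$ with $t_2>0$. Then $(\Phi^{-t-jt_2}z)_j$ is a Cauchy sequence, whose limit lies on the periodic orbit within $Ce^{-\lambda't}$ of $\Phi^{-t}z$. This again violates (R3), and the claim follows.

Consequently, if the two neighbourhoods are small, all sufficiently short chords of $\mathcal H$ are almost tangent to $E^c$. By (R2), $d\pi$ is injective on $E^c$. Together with (R4), this gives the bi-Lipschitz property. Next choose $t_3$ with $\|D\Phi^{\pm t_3}|_{E^c}\|<e^{(1+\eta)\lambda t_3}$. The maps $\Phi^{\pm t_3}$ stretch short chords by at most this factor. Iteration gives (7.1), which is trivial once the right side is bounded below. ∎

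**Proof of Proposition 2.1.** Take $\eta=\theta/10$. Let $\mathcal G$ be the union of the $C^2$-neighbourhoods of Lemma 7.2, over all metrics with a regular loop. We shrink them so that the loop persists inside $\mathcal U$. This set is open. By Contreras' theorem and Lemma 7.1, it is dense and has the approximation property.

Let $g\in\mathcal G$, and fix a large integer $J$. By the Smale–Birkhoff theorem, a small section transverse to $\gamma_1$ contains a Cantor subset of $\mathcal H$ on which the return map is conjugate to the full shift on two symbols. The symbol records whether the orbit winds $J$ or $J+1$ times around $\gamma_0$. For $J$ large, the return times lie between $(1-\eta)J\ell_0$ and $(1+\eta)J\ell_0$. Put $L=\lambda J\ell_0$, and assume that $\eta L\ge\log4$.

If the codes of $z,z'$ agree for $|i|<a$, hyperbolicity gives
$$\operatorname{dist}(z,z')\le Ce^{-(1-\eta)^2La}. \tag{7.2}$$
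If they differ at some $|i|\le a$, the two orbits separate by a fixed amount within time $(1+\eta)J\ell_0(a+1)$. Then (7.1) gives
$$\operatorname{dist}(z,z')\ge C^{-1}e^{-(1+\eta)^2La}. \tag{7.3}$$
The constants do not depend on $a$.

Choose a binary de Bruijn sequence of order $2a+1$. This is a sequence of period $2^{2a+1}$ in which every word of length $2a+1$ occurs exactly once per period. Let $\gamma$ be the closed geodesic with this code. Its length is comparable to $4^a\le e^{\eta La}$.

Any two distinct crossings of the section by $\gamma$ satisfy (7.3). Every word of length $2a-1$ occurs four times, so each crossing has another one satisfying (7.2). Every point of the orbit reaches the section in bounded time, and $\pi|_{\mathcal H}$ is bi-Lipschitz. Hence $\gamma$ is simple, (G2) holds, and for every $t$
$$\delta:=C^{-1}e^{-(1+\eta)^2La}\le\min_{|t'-t|\ge r_0}\operatorname{dist}(\gamma(t),\gamma(t'))\le C^2e^{4\eta La}\delta ,$$
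with a larger constant $C$. Since $4\eta<\theta$, this gives (G1) for large $a$. Finally, (G3) follows from the exponential dichotomy of the Jacobi equation, which is uniform on $\mathcal H$. ∎
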